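\documentclass{scrartcl}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gal}{\mathrm{Gal}}
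\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hom}{\mathrm{Hom}}

\title{Computation of Hecke operators in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a space of algebraic modular forms for a definite unitary, symplectic or odd orthogonal group, of any rank, weight and level. We prove that its Hecke operators at a prime $\fp$ can be computed exactly in expected time polynomial in $\log \Nm\fp$. The same holds for the Hecke eigenvalues of every regular algebraic, essentially (conjugate) self-dual cusp form on $\GL_n$ over a totally real or CM field, including the forms for which no motive is known. The results are unconditional, and in regular weight the algorithm is deterministic.
\end{abstract}

\section{Introduction}
Kneser's $p$-neighbours of a positive definite lattice lie in its genus \cite{Kneser}. Counting how many of them fall into each isometry class gives a square matrix, the simplest example of a Hecke operator on the algebraic modular forms of Gross \cite{Gross}. For a fixed genus this matrix has fixed size and its entries have $O(\log p)$ digits, while the number of neighbours grows like a power of $p$. One would like to find the matrix without visiting the neighbours.

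The general algorithms of Lansky and Pollack \cite{LP}, Loeffler \cite{Loeffler} and Greenberg and Voight \cite{GV} do visit every coset in a double coset. Sch\"onnenbeck \cite{Sch}, building on an idea of Eichler, factors Hecke operators through intertwining operators between parahoric levels. For compact forms of $\Sp_{2n}$ this gives the whole spherical Hecke algebra, and for $\Sp_4$ it lowers the number of cosets from about $p^6$ to about $p^3$. The cost is still a power of $p$, with an exponent quadratic in the rank (cf.\ \cite{Assaf} for orthogonal groups). A running time polynomial in $\log p$ was obtained for elliptic modular forms of level one by Couveignes, Edixhoven and their collaborators \cite{CE}, and extended to higher level by Bruin \cite{Bruin}. We know of no such result for general forms of higher rank.

In this article we obtain a running time polynomial in $\log p$ for definite unitary, symplectic and odd orthogonal groups of every rank over every totally real field, and for even orthogonal groups under a condition on the weight (Theorem \ref{main}). We deduce this from a theorem on $\GL_n$ (Theorem \ref{gln}). As in \cite{Schoof,CE}, we compute Galois representations $\rho$ modulo many small primes $\ell$. There are three obstacles.

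First, the relevant Shimura varieties have large dimension. The use of pencils and covers of the line to compute cohomology modulo $\ell$ was proposed for surfaces in \cite{CE,EdJS}. Javanpeykar \cite{Jav} bounded the heights of the covers, and Saxena and Venkatesh \cite{SV} gave a randomized point counting algorithm for a fixed surface. We prove the version of this method that we need.

Second, $\rho$ is not always known to occur in the cohomology of any variety. This happens already for Hilbert modular forms of weight two (cf.\ \cite{Blasius}), and it affects the trivial weight, which is the one that counts lattices. Caraiani \cite{Car1,Car2} realized $\rho\otimes\rho$, but this loses the sign of each Frobenius element. Recovering the sign is a central embedding problem for a number field of growing degree. Serre and Crespo \cite{Serre84,Crespo} treated such problems by trace forms when the obstruction is a Stiefel--Whitney class. We treat arbitrary classes, by applying Merkurjev's theorem to the generic torsor under a Sylow $2$-subgroup (Theorem \ref{lift}).

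Third, the right representation must be picked out of a list without using the Riemann hypothesis. We show that a finite set of test primes, independent of $\ell$, is enough.

Section \ref{forms} states the results and reduces them to a theorem on compatible systems. Sections \ref{covers} and \ref{cohomology} deal with the first obstacle and Section \ref{lifting} with the second. Section \ref{algorithm} removes the third and assembles the algorithm.

\section{Algebraic modular forms and compatible systems}\label{forms}
\subsection{Conventions}
A \emph{Las Vegas} algorithm uses random bits and always returns the correct answer. Its running time is the expected number of bit operations. An algorithm attached to fixed data may contain finitely many constants depending on those data, and all implied constants and exponents may depend on them too. We do not discuss how to find these constants and make no claim of practicality. We use freely the standard polynomial time algorithms for number fields \cite{Lenstra}, and Las Vegas factorization of polynomials over local fields \cite{CG}. The absolute Galois group of a field $F$ is $G_F$, and Frobenius elements are geometric.

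\subsection{Hecke operators}
Let $k$ be a totally real number field. Let $\mathbb D$ be $k$, a CM quadratic extension of $k$, or a totally definite quaternion algebra over $k$. Let $\GG$ be the identity component of the isometry group of a totally definite hermitian form over $\mathbb D$, of rank at least $3$ if $\mathbb D=k$. Thus $\GG$ is a special orthogonal group, a unitary group or a compact form of a symplectic group. Let $\hat k$ be the finite adeles, $K\subset\GG(\hat k)$ an open compact subgroup, and $V$ an absolutely irreducible algebraic representation of $\mathrm{Res}_{k/\Q}\GG$ over a number field. The space
\[
M(V,K)=\{f:\GG(\hat k)/K\to V \mid f(g\gamma)=gf(\gamma)\text{ for } g\in\GG(k)\}
\]
has finite dimension \cite{Gross}. For almost all primes $\fp$ the group $K$ has a hyperspecial direct factor $K_\fp$. Its double cosets are indexed by the dominant cocharacters $\mu$ of a maximal split torus. If the double coset of $\mu$ is $\bigsqcup_i\gamma_iK_\fp$, put $(T(\fp,\mu)f)(\gamma)=\sum_if(\gamma\gamma_i)$. Write $|\mu|$ for the sum of the absolute values of the coordinates of $\mu$.

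For orthogonal groups of even degree, and only for these, we make two restrictions. The last coordinate of the highest weight of $V$ must be nonzero at each real place. And if the outer automorphism moves $\mu$ to $\mu'\neq\mu$, then $T(\fp,\mu)$ stands for the sum of the operators of $\mu$ and $\mu'$.

\begin{Theorem}\label{main}
Fix $\GG$, $V$, $K$ and a basis of $M(V,K)$. There is a Las Vegas algorithm which, given $\fp$ outside a finite set and $\mu$, computes the matrix of $T(\fp,\mu)$ in time polynomial in $\log\Nm\fp$ and $|\mu|$. If the highest weight of $V$ is regular, the algorithm is deterministic.
\end{Theorem}

Taking $V$ trivial and $K$ the stabilizer of a lattice gives the following.

\begin{Corollary}
Fix two lattices $L,L'$ in a genus of totally definite hermitian lattices, quaternion hermitian lattices, or quadratic lattices of odd rank. For almost all $\fp$, the number of $\fp$-neighbours of $L$ isometric to $L'$ can be computed in Las Vegas time polynomial in $\log\Nm\fp$.
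\end{Corollary}

Quadratic lattices of even rank are not covered, because their trivial weight transfers to a singular weight on $\GL_n$.

Let $F$ be a totally real or CM field. We call a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$ \emph{polarizable} if it is essentially self-dual, respectively essentially conjugate self-dual, as in \cite[\S2.1]{BLGGT}. It is \emph{Shin-regular} if $n$ is odd, or if at some embedding its weight $a_1\geq\dots\geq a_n$ has $a_i>a_{i+1}$ for some odd $i$. Its Hecke polynomial $P_\fp$ at an unramified prime is the characteristic polynomial of the Satake parameter of $\pi_\fp\otimes|\det|^{(1-n)/2}$.

\begin{Theorem}\label{gln}
Fix a polarizable regular algebraic cuspidal representation $\pi$. Then $P_\fp$ can be computed in Las Vegas time polynomial in $\log\Nm\fp$. If $\pi$ is Shin-regular, the algorithm is deterministic.
\end{Theorem}

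\begin{proof}[Proof that Theorem \ref{gln} implies Theorem \ref{main}]
The operators $T(\fp,\mu)$ commute and are normal, so a fixed change of basis over a number field diagonalizes them all. It suffices to compute the eigenvalues on one automorphic representation $\tau$ of $\GG$.

Let $F$ be the centre of $\mathbb D$. We use the weak transfer for classical groups, in the form proved by Shin \cite[\S2.5]{Shin24} following Arthur \cite{Arthur}. Its one hypothesis, the twisted weighted fundamental lemma, has been established in \cite{HD}. It provides pairs $(\pi_i,d_i)$, with $\pi_i$ unitary cuspidal on $\GL_{n_i}(\A_F)$, which are permuted by (conjugate) duality. The isobaric sum of the representations
\[
\pi_i\otimes|\det|^{(d_i+1)/2-j},\qquad 1\leq j\leq d_i,
\]
has the infinitesimal character, and almost all Satake parameters, that come from $\tau$ by the standard representation of the dual group (by base change in the unitary case).

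This infinitesimal character is regular, and its entries lie all in $\Z$ or all in $\frac12+\Z$. So $\pi_i$ or $\pi_i\otimes|\det|^{1/2}$ is regular algebraic. By the purity lemma \cite[Lemme 4.9]{Clozel}, $\pi_i$ and its (conjugate) dual have the same infinitesimal character. Regularity then forces them to be isomorphic. Hence Theorem \ref{gln} computes the Satake parameters of every $\pi_i$. If $V$ has regular highest weight, distinct entries differ by at least $2$, so all the constituents are Shin-regular.

We thus know the characteristic polynomial of the transferred Satake parameter. The Satake transform of $T(\fp,\mu)$ is a polynomial in its coefficients and the inverse of its constant term. Macdonald's formula \cite{Casselman} gives this polynomial in time polynomial in $|\mu|$ and $\log\Nm\fp$, since the number of variables is fixed.
\end{proof}

The argument for $\tau$ did not use compactness. For a Siegel cuspidal eigenform of degree $g$ and weight $\kappa\geq g+1$ the transferred infinitesimal character is $0,\pm(\kappa-1),\dots,\pm(\kappa-g)$, which is regular. So we also obtain:

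\begin{Corollary}
The standard Euler factor at a good prime $p$ of a fixed Siegel cuspidal eigenform of degree $g$ and weight at least $g+1$ can be computed in Las Vegas time polynomial in $\log p$.
\end{Corollary}

\subsection{Compatible systems}
\begin{Definition}\label{system}
Let $F,E$ be number fields, $S$ a finite set of rational primes and $e\in\{1,2\}$. A \emph{compatible system of exponent $e$} consists of monic polynomials $P_\fp\in E[T]$ of degree $n$, for the primes $\fp$ of $F$ outside $S$, with the following properties.
\begin{enumerate}
\item[(a)] For each prime $\lambda\mid\ell$ of $E$ there is a continuous $\rho_\lambda:G_F\to\GL_n(\bar E_\lambda)$, unramified outside $S\cup\{\ell\}$, whose Frobenius polynomials are the $P_\fp$.
\item[(b)] For almost all $\lambda$, the representation $\rho_\lambda$ is crystalline above $\ell$, with Hodge--Tate weights in a fixed interval.
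\item[(c)] There are a finite extension $F'/F$, a smooth projective $X/F'$ and $w\in\Z$ such that, at almost all primes of $F'$, every Frobenius eigenvalue of $\rho_\lambda^{\otimes e}$ is a Frobenius eigenvalue of $H^*(X_{\bar\Q},\Q_\ell)(w)$.
\end{enumerate}
\end{Definition}

By the Weil conjectures, (c) does not depend on $\lambda$. The rest of the article proves the next theorem.

\begin{Theorem}\label{compatible}
For a fixed compatible system of exponent $e$, the polynomial $P_\fp$ can be computed in Las Vegas time polynomial in $\log\Nm\fp$. If $e=1$, the algorithm is deterministic.
\end{Theorem}

\begin{proof}[Proof that Theorem \ref{compatible} implies Theorem \ref{gln}]
The Hecke polynomials have coefficients in a number field \cite{Clozel} and satisfy (a) and (b) by \cite[Thm.\ 2.1.1]{BLGGT}. After a solvable base change to a CM field and a twist by an algebraic Hecke character, $\pi$ is cuspidal and conjugate self-dual (cf.\ \cite[Lemma 4.1.4]{CHT}).

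Let $X_0$ denote a suitable fibre power of the universal abelian scheme over a compact unitary Shimura variety. Work over a finite extension of $F$, up to semisimplification and up to a twist by an algebraic Hecke character. Then $\rho_\lambda$ occurs in the cohomology of such an $X_0$ if $\pi$ is Shin-regular \cite[\S\S6--7]{Shin11}, and $\rho_\lambda^{\otimes2}$ does if $n$ is even (\cite[\S7]{Car1}, \cite[\S2]{Car2}). Over a finite extension, every algebraic Hecke character occurs in a Tate twist of the cohomology of a CM abelian variety $A$ \cite[Ch.\ 1]{Schappacher}. So (c) holds with $X=X_0\times A$.
\end{proof}

\section{Covers of the projective line}\label{covers}
In this section and the next, $k\subset\C$ is any number field. To \emph{compute} an action of $G_k$ on a finite set means to give a finite Galois extension $L/k$ inside $\C$ through which it factors, together with the action of $\Gal(L/k)$.

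Fix a finite set $B\subset\PP^1(k)$ with $|B|\geq3$ and $0\notin B$. Put $U=\PP^1\setminus B$, and fix free generators of $\Pi=\pi_1(U(\C),0)$. The rational base point gives an action of $G_k$ on the profinite completion $\hat\Pi$.

\begin{Proposition}\label{cover}
Given a surjection $\Pi\to Q$ onto a finite group whose kernel in $\hat\Pi$ is $G_k$-stable, the action of $G_k$ on $Q$ can be computed in deterministic time polynomial in $N=|Q|$.
\end{Proposition}

Let $Y\to\PP^1$ be the associated cover, $y_0$ its base point and $t$ the coordinate on $\PP^1$. The pair $(Y,y_0)$ is defined over $k$, and the fibre $Y_0$ over $0$ is $Q$ as a $G_k$-set. Its splitting field $L$ has degree at most $|\mathrm{Aut}\,Q|\leq N^{|B|}$. Replacing $Q$ by the image of $\Pi$ in $Q\times H_1(U(\C),\Z/4)$, we may assume that $Y$ has genus $g\geq2$. Note that $g=O(N)$.

Let $W=H^0(Y,\Omega^1)$. Let $J$ send a differential $\omega$ to the first $2g$ Taylor coefficients of $\omega/dt$ at each point of $Y_0$. This is an injection into a space of dimension $2gN$. We bound the height of the subspace $J(W)$ and then approximate it.

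\subsection{Heights}
Give $W\otimes\C$ the $L^2$-norm.

\begin{Lemma}\label{height}
The Pl\"ucker point of $J(W)$ has logarithmic height $N^{O(1)}$. The least singular value of $J$ on $W\otimes\C$ is at least $\exp(-N^{O(1)})$.
\end{Lemma}
\begin{proof}
Work over a finite extension of $L$ over which $Y$ has a stable model. At a finite place $v\mid p$, norm $W$ by the sections of the dualizing sheaf. Put $c_v=\min(1,\min_{b\in B}|b|_v)$ and $r_v=c_v|N|_v^3$.

We claim that the cover splits over the disc $|t|<r_v$. Bounds of this kind go back to \cite{DR}. Rescale $t$ so that $c_v=1$, and let $A$ be the normalization of $\CO_v[[t]]$ in the cover. It is \'etale away from $p$. If $p\nmid N$, Abhyankar's lemma and purity make it \'etale after an extension of constants, and the claim follows. Suppose $p\mid N$. An extension of complete discrete valuation rings of characteristic zero, of degree $d$ and ramification index $e$, has different exponent at most $e-1+e\,\mathrm{ord}(d)$ (Lenstra, see \cite[Prop.\ 4.1.1]{Jav}). So the different of $A$ divides $pN$ in codimension one, and $pN\,d/dt$ preserves $A$. The Taylor series of the elements of $A$ therefore converge for $|t|<|p^2N|_v$. This proves the claim.

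Each sheet over $|t|<r_v$ is an open disc in $Y$. It therefore lies in one formal fibre of the stable model \cite[\S4]{BPR}, which is a disc or an annulus. In both cases an integral differential restricts to $h\,du$ with $|h|\leq1$ and $|u|<1$. Cauchy's estimate gives $\|J\|_v\leq r_v^{-2g}$. At archimedean places it gives $\|J\|_v\leq\exp(O(g))$.

With the usual weights $n_v$, and Euclidean norms at infinity, we have
\[
0\leq h(J(W))=\sum_vn_v\log\|{\textstyle\bigwedge^g}J\|_v-h_{\mathrm{Fal}}(Y).
\]
The positive terms of the sum total $O(g^2\log N)$, and $h_{\mathrm{Fal}}(Y)\geq-g\log2\pi$ by Bost's inequality (see \cite[Lemma 2.4.4]{Jav}). This bounds the height. It also shows that the negative terms total at least $-N^{O(1)}$. The places above $k\subset\C$ all give the same norm, and their total weight is at least $1/[k:\Q]$. Hence $\|\bigwedge^gJ\|\geq\exp(-N^{O(1)})$ there. The least singular value is at least $\|\bigwedge^gJ\|/\|J\|^{g-1}$.
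\end{proof}

\subsection{Approximation}
We match power series on overlapping discs, in the spirit of the numerical method of \cite{KMSV}.

\begin{Lemma}\label{numerics}
The orthogonal projector onto $J(W\otimes\C)$ can be computed to within $2^{-s}$ in time polynomial in $N$ and $s$.
\end{Lemma}
\begin{proof}
Fix finitely many discs $\Delta_j=\{|t_j|<1\}$, given by algebraic M\"obius coordinates, with the following properties. The half-discs $|t_j|<\frac12$ cover $\PP^1(\C)$. The disc $|t_j|<2$ meets $B$ at most in its centre. Each point of $B$ lies in only one $\Delta_j$. One of the $t_j$ is a multiple of $t$. For $i\neq j$, cover the intersection of the closed half-discs by finitely many closed discs in $\Delta_i\cap\Delta_j$, called patches.

The components of the preimages of the $\Delta_j$ are $O(N)$ unit discs in $Y$, with coordinates $z=t_j^{1/e}$, $e\leq N$. Let $\mathcal P$ be the space of families $x=(x_\alpha)$ of differentials on these discs that are polynomial in $z$ of degree less than $T$. Give it the $L^2$-norm. Let $\delta x$ be the family of differences $x_\alpha-x_\beta$ on the lifted patches, again with the $L^2$-norm. The map $J$ makes sense on $\mathcal P$. Consider the ellipsoid
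\[
\mathcal E=\{Jx \mid x\in\mathcal P,\ \|x\|^2+\varepsilon^{-2}\|\delta x\|^2\leq1\}.
\]
We show that, for some $A=\exp(N^{O(1)})$ and $T=O(N\log(1/\varepsilon))$, it contains the ball of radius $1/A$ in $J(W\otimes\C)$ and lies within $A\varepsilon$ of this subspace.

A global differential extends to $|z|<2^{1/e}$, so truncating it causes a relative error $O(2^{-T/N})$. Truncation does not change its image under $J$ if $T\geq2g$. With Lemma \ref{height} this gives the first assertion.

For the second, let $\nu$ be the pullback of the spherical measure to $Y$. On each unit disc $\nu$ has density $O(N^2)$, so a smooth function $u$ is within $O(N)\|du\|$ of a constant in $L^2(\nu)$. The lifted patches have measure bounded below, and they connect the $O(N)$ discs. Comparing the constants along chains gives
\[
\min_c\|u-c\|_{L^2(\nu)}\leq N^{O(1)}\|du\|.
\]
Now let $\|\delta x\|\leq\varepsilon$. Glue the $x_\alpha$ by a fixed partition of unity subordinate to the half-discs. We get a $(1,0)$-form $\eta$ that is within $O(\varepsilon)$ of $x$ above the half-discs, and $\|d\eta/\nu\|_{L^2(\nu)}=O(\varepsilon)$. Write $\eta=\omega+\partial u$ with $\omega$ holomorphic. By Stokes' theorem, $\|du\|^2=2\|\partial u\|^2$ is a constant multiple of $|\int\overline{(u-c)}\,d\eta|$. Hence $\|\partial u\|\leq N^{O(1)}\varepsilon$, and Cauchy's estimate gives $\|Jx-J\omega\|\leq A\varepsilon$.

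The ellipsoid is the image of the unit ball under $G^{1/2}$, where $G=J(1+\varepsilon^{-2}\delta^*\delta)^{-1}J^*$. We may assume $\|J\|\leq A$. By the two assertions, $G$ is within $O(A^2\varepsilon)$ of a positive matrix which is at least $A^{-2}$ on $J(W\otimes\C)$ and zero on the orthogonal complement. So $G(G+\sqrt\varepsilon)^{-1}$ is within $O(A^2\sqrt\varepsilon)$ of the projector.

It remains to compute $\delta^*\delta$. The incidences of discs and patches are read off from $Q$ by fixed words in the generators of $\Pi$. The matrix entries are inner products of forms $z^adz$ on patches. They are given by geometrically convergent series, because the patches are compact and avoid $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
Take the basis of $W$ that is in reduced echelon form with respect to Taylor coefficients at $y_0$. It is defined over $k$. For $y\in Y_0$, let $A_y$ be the matrix in this basis of the deck transformation taking $y_0$ to $y$. Then $\sigma(A_y)=A_{\sigma y}$ for $\sigma\in G_k$, and the $A_y$ are distinct because $g\geq2$. So it suffices to compute the $A_y$ exactly.

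The entries of $A_y$ are the Taylor coefficients of the basis at $y$ in the pivot positions. They are therefore ratios of Pl\"ucker coordinates of $J(W)$. All such ratios lie in $L$ and have height $N^{O(1)}$, so the nonzero ones have absolute value at least $\exp(-N^{O(1)})$. Lemma \ref{numerics} thus finds the pivots and approximates the $A_y$ to any polynomial precision. The algorithm of \cite{KLL} recovers their entries as algebraic numbers.
\end{proof}

\section{Cohomology modulo $\ell$}\label{cohomology}
A \emph{realization} is a finite-dimensional $\Q$-vector space $H$ with a continuous linear action of $G_k$ on $H\otimes\hat\Q$. A lattice in $H$ gives a Galois module $H_\ell$ over $\F_\ell$ for almost all $\ell$. Call $H$ \emph{computable} if, after a fixed finite extension of $k$, the action on $H_\ell$ can be computed in deterministic time polynomial in $\ell$ for almost all $\ell$. The action is to be given in a fixed basis of the lattice. Morphisms are fixed rational matrices, so computability passes to direct sums, subobjects, quotients and Tate twists.

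\begin{Proposition}\label{etale}
For a smooth projective $X/k$ the realizations $H^i(X)=H^i(X(\C),\Q)$ are computable.
\end{Proposition}
\begin{proof}
We use induction on the dimension, which we may assume positive, and take $X$ geometrically connected. Blowing up only enlarges the cohomology, so assume there is a surjection $f:X\to\PP^1$. After extending $k$ and changing the coordinate, $f$ is smooth over some $U$ as in Section \ref{covers}. Let $X_0=f^{-1}(0)$, and let $Z$ be a resolution of the components of $f^{-1}(B)$.

Let $H'\subset H''\subset H^i(X)$ be the kernels of restriction to $f^{-1}(U)$ and to $X_0$. Then $H'$ is a quotient of $H^{i-2}(Z)(-1)$ \cite[Cor.\ 8.2.8]{Deligne}. By the Leray spectral sequence, $H''/H'$ embeds into $H^1(U,R^{i-1}f_*\Q)$. Finally $H^i(X)/H''$ embeds into $H^i(X_0)$. An ample class defines a Galois-equivariant polarization of $H^i(X)$, which is nondegenerate on every Hodge substructure. So the filtration splits in the category of realizations, and only $H^1(U,R^{i-1}f_*\Q)$ remains to be treated.

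For almost all $\ell$ its reduction is $H^1(\Pi,M)$, with $M=H^{i-1}(X_0)_\ell$. The group $\Pi$ acts on $M$ by the reductions of fixed integer matrices, and the action of $G_k$ on $M$ is known by induction. Let $Z^1$ be the space of cocycles $\Pi\to M$; its dimension is bounded. Let $Q$ be the image of
\[
\Pi\to\Hom(Z^1,M)\rtimes\GL(M),\qquad \gamma\mapsto\bigl(z\mapsto z(\gamma),\ \gamma|_M\bigr).
\]
Then $|Q|\leq\ell^{O(1)}$, and the kernel in $\hat\Pi$ is $G_k$-stable. Every cocycle factors through $Q$, and $(\sigma z)(\gamma)=\sigma(z(\sigma^{-1}\gamma))$. So Proposition \ref{cover} computes the action on $Z^1$, and hence on $H^1(\Pi,M)$.
\end{proof}

\section{Central embedding problems}\label{lifting}
Fix a number field $F$, an integer $b$ and a sufficiently large finite set $S$ of rational primes. In particular $2\in S$, and $R_0=\CO_F[1/S]$ is a principal ideal domain with units of all signatures. For a prime $\ell$ put $\Sigma=S\cup\{\ell\}$ and $R=\CO_F[1/\Sigma]$.

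\begin{Theorem}\label{lift}
Suppose we are given $\ell$, a Galois extension $L/F$ unramified outside $\Sigma$ whose group $\Gamma$ has Sylow $2$-subgroups of order at most $b$, and a central extension $\tilde\Gamma$ of $\Gamma$ by $\{\pm1\}$.
\begin{enumerate}
\item In Las Vegas time polynomial in $\ell$ and the input length, one can decide whether $G_F\to\Gamma$ lifts to $\tilde\Gamma$, and if so produce a description of one lift $\xi$ that is unramified outside $\Sigma$.
\item For any odd prime $\fp$, the restriction of $\xi$ to $G_{F_\fp}$ can then be computed, up to conjugacy, in Las Vegas time polynomial in $\ell$, the input length and $\log\Nm\fp$.
\end{enumerate}
\end{Theorem}

We will not compute the field cut out by $\xi$. The description is a Lagrangian of a quadratic form, that is, a totally isotropic direct summand of half the rank.

\subsection{Isotropic subspaces}
All forms over $F$ are nondegenerate. ``Signature zero'' refers to all real places. An output has \emph{linear size} if its length is at most a constant times that of the input. We have to avoid factoring determinants. To do so we enlarge the form using random primes, an idea taken from Castel \cite{Castel}.

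\begin{Lemma}\label{reduce}
Given an integral quadratic $\CO_F$-lattice of bounded rank and bounded discriminant, a maximal totally isotropic subspace of linear size can be found in polynomial time.
\end{Lemma}
\begin{proof}
Diagonalize the form over $F$ as $\sum a_jx_j^2$, and use the Euclidean form $\sum_{\tau,j}|\tau(a_jx_j^2)|$, with $\tau:F\to\C$. The lattice has bounded covolume, and its non-isotropic vectors have length at least $1$. Compute an LLL-reduced $\Z$-basis. Either it contains an isotropic vector, or all its vectors have bounded length. In the second case the Gram matrix lies in a finite set, and a table gives an isotropic vector if there is one. Given an isotropic $x$, continue with the lattice induced on $x^\perp/Fx$, whose discriminant divides the original one.
\end{proof}

Call a prime element of $R_0$ \emph{useful} if its norm is a prime number and some unit of $R_0$ is a non-square modulo it.

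\begin{Lemma}\label{primes}
Given a nonzero ideal $\fm\subset R_0$ and $a\in(R_0/\fm)^*$, one can find in Las Vegas polynomial time an element $s$ and one or two coprime useful primes, all of linear size, such that the product of the primes is $as^2$ modulo $\fm$.
\end{Lemma}
\begin{proof}
Let $\mathcal C$ be the quotient of $(R_0/\fm)^*$ by squares and by $R_0^*$. It is the group of an abelian extension of $F$ of conductor dividing $\fm$, split at $S$ and at infinity. As $R_0$ is principal, this extension is linearly disjoint from $F(\sqrt{R_0^*})$, whose group $\mathcal U$ has $\F_2$-rank at least $2$.

Let $x=(2\Nm\fm)^C$ with $C$ large. By \cite[Thm.\ 1.4]{TZ}, each class in $\mathcal C\times\mathcal U$ contains $\gg x/(|\mathcal C|\log x)$ primes of norm at most $x$, except possibly the classes in the kernel of one nontrivial quadratic character $\chi_1$. Primes of higher degree are negligible. Call a class in $\mathcal C$ rich if it contains this many useful primes. If $\chi_1$ is absent, all classes are rich. The same holds if $\chi_1$ is nontrivial on $\mathcal U$, because it then takes both values on $\mathcal U\setminus\{1\}$. Otherwise all classes outside a subgroup of index $2$ are rich. So either $a$ is rich, or $a'$ and $a/a'$ are both rich for half of all $a'$.

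To search a class $a'$, choose at random $s\in(R_0/\fm)^*$, a representative $u$ of $R_0^*/R_0^{*2}$, and then $y\in\CO_F$ with $y\equiv a'us^2$ in a box of side $C'x^{1/[F:\Q]}$. Every ideal of $R_0$ of norm at most $x$ has a generator in this box. If the ideal lies in the class, that generator is drawn with probability $\gg|\mathcal C|/x$. So for a rich class $y/u$ is a useful prime with probability $\gg1/\log x$, and we can test whether it is.
\end{proof}

\begin{Lemma}\label{isotropic}
Fix an even $m\geq14$. In a form over $F$ of dimension $m$ and signature zero, an isotropic vector of linear size can be found in Las Vegas polynomial time.
\end{Lemma}
\begin{proof}
Diagonalize the form as $\langle a_1,\dots,a_m\rangle$ in a basis $(e_i)$. By taking greatest common divisors, find pairwise coprime elements $d\in R_0$ such that, after removing squares, each $a_i$ is a unit times a product of distinct $d$'s. Scale the form so that each $d$ occurs in at most $m/2$ entries.

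Say that occurrences of $d$ in $a_i$ and $a_j$ are \emph{matched} if we know $s\in R_0$ with $a_i/d+s^2a_j/d\equiv0\pmod d$. Adjoining $(e_i+se_j)/d$ to the lattice then keeps it integral and divides its determinant by $d^2$. This can be done simultaneously for disjoint pairs of occurrences.

We enlarge the form in $m/2$ rounds. In each round, select one unmatched occurrence of every $d$ that has one, and let $d^*$ be the product of these $d$. Append an entry $d^*x$. Here $x$ is chosen by the Chinese remainder theorem to be prime to all previous entries and to match all selected occurrences. Then count $x$ among the $d$'s. In all rounds but the last, choose the new entries alternately totally positive and totally negative. In the last round take $x$ from Lemma \ref{primes}.

Now only the prime factors $\varpi$ of the last $x$ are unmatched. Each is matched by appending $u\varpi$ for a suitable unit $u$ and extracting a square root modulo $\varpi$.

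We have added $t\leq m/2+2$ dimensions. The enlarged form has linear size and signatures of absolute value at most $4$. It contains a known unimodular $R_0$-lattice, hence a known integral $\CO_F$-lattice of bounded discriminant. By Hasse--Minkowski its Witt index is at least $(m+t-4)/2>t$. So the subspace found by Lemma \ref{reduce} meets $F^m$ nontrivially.
\end{proof}

\begin{Proposition}\label{lagrangian}
Given a unimodular quadratic $R$-module of any even rank and of signature zero, one can find a Lagrangian, or show that none exists, in Las Vegas time polynomial in $\ell$ and the input length.
\end{Proposition}
\begin{proof}
Diagonalize over $F$. The sign vectors of the entries sum to zero. By Gordan's lemma the entries can be grouped into blocks of bounded even dimension and signature zero. Merge the blocks along a balanced binary tree. At each node, use Lemma \ref{isotropic} to split off hyperbolic planes until the dimension is at most $12$. Sizes grow by a constant factor at each of the logarithmically many levels, so they stay polynomial.

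We obtain a totally isotropic $I$ with $\dim I^\perp/I\leq12$. The $R$-lattice induced on $I^\perp/I$ is unimodular. Choose an integral $\CO_F$-lattice spanning it, and enlarge this step by step to a maximal one, by exhaustive search at the primes above $\Sigma$. If $I^\perp/I$ is hyperbolic, the discriminant is now bounded. Lemma \ref{reduce} finishes the task.
\end{proof}

\subsection{Spin structures}\label{spin}
Let $H_m$ be the hyperbolic form of rank $2m$, and work over schemes on which $2$ is invertible. An $\SO(H_m)$-torsor is an oriented unimodular quadratic module $\varphi$. The orientation distinguishes one of the two families of Lagrangians. A \emph{spin structure} on $\varphi$ is a lift to a $\Spin(H_m)$-torsor. Spin structures form a $\mu_2$-gerbe $\CS(\varphi)$, whose class over a field is the Clifford invariant. In the same way, the lifts of a $\Gamma$-torsor to $\tilde\Gamma$ form a $\mu_2$-gerbe. By an equivalence of such gerbes we mean a morphism that is the identity on $\mu_2$. Two objects of a gerbe differ by a $\mu_2$-torsor, and so do two equivalences.

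A \emph{frame} is a basis of a Lagrangian in the distinguished family. Its stabilizer is unipotent and lifts to the spin group, so a frame defines a spin structure. The subgroup $\SL_m$ lifts too, and $\mathrm{diag}(A,{}^tA^{-1})$ has spinor norm $\det A$. This gives the following rule.
\begin{itemize}
\item[(F1)] Over a field, the spin structures of two frames differ by the square class of the determinant of the projection from one frame to the other along a common complementary Lagrangian.
\end{itemize}

Let $A'/A$ be finite \'etale of degree $r$ and let $4\mid m$. The symmetric group $S_r$ acts on $H_m^{\oplus r}$ through $\SL_{mr}$. So there is a homomorphism
\[
\Spin(H_m)^r\rtimes S_r\to\Spin(H_{mr}),
\]
which is the product map on $\mu_2^r$. Pushing out along it turns a spin structure on $\varphi/A'$ into one on the trace form $\Tr_{A'/A}\varphi$. We call this the \emph{transfer}.
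\begin{itemize}
\item[(F2)] If $(\omega_i)$ is a basis of $A'/A$, the transfer takes the spin structure of a frame $(e_j)$ to that of the frame $(\omega_ie_j)$.
\end{itemize}
Indeed, over a splitting algebra the latter frame differs from the union of the conjugates of $(e_j)$ by a matrix of determinant $\mathrm{disc}(\omega_i)^{m/2}$, which is a square in $A$.

\subsection{The generic form}
Let $P$ be a group of order at most $b$ and $\tilde P$ a central extension of it by $\{\pm1\}$. There are finitely many such pairs, so everything in this subsection belongs to the fixed data. Let $P$ act on the affine space over $R_0$ given by two copies of its regular representation. The action is free outside codimension two.

For invariant polynomials $f,g$ vanishing on the non-free locus, let $\CX$ be the quotient by $P$ of the complement of $\{f=g=0\}$. Let $D\subset\CX$ be the reduced zero locus of $f$; it is affine. Let $\CG_P$ be the gerbe on $\CX$ of lifts of the tautological $P$-torsor to $\tilde P$.

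\begin{Proposition}\label{generic}
For $S$ large there are such $f,g$, coprime and with $f$ nonconstant, and the following data.
\begin{enumerate}
\item A quadratic vector bundle $\Phi$ on $\CX$ of rank $2m$, with $4\mid m$, which is unimodular and oriented outside $D$. The quotient $\CR=\Phi^\vee/\Phi$ is a vector bundle on $D$ with a nondegenerate form valued in $\CO(D)|_D$.
\item An equivalence $\theta:\CG_P\to\CS(\Phi)$ over $\CX\setminus D$.
\item One of the two families of Lagrangians of $\CR$, called good, with this property. Let $O$ be a discrete valuation ring, $x\in\CX(O)$ with $f(x)\neq0$, and $\Lambda\subset x^*\CR$ a good Lagrangian. Then the preimage $\Phi_\Lambda$ of $\Lambda$ in $x^*\Phi^\vee$ is unimodular, and $x^*\theta$ extends to an equivalence $x^*\CG_P\to\CS(\Phi_\Lambda)$ over $O$.
\end{enumerate}
\end{Proposition}
\begin{proof}
By Merkurjev's theorem \cite{Merkurjev}, every Brauer class of order at most $2$ over a field of characteristic not $2$ is the Clifford invariant of a form of even dimension and trivial discriminant. Apply this to the class of $\CG_P$ over the field of invariant rational functions. We obtain a form $\langle a_1,\dots,a_{2m-2}\rangle\perp H_1$, with invariant polynomials $a_j$ and $4\mid m$, and an equivalence $\theta$ at the generic point. Choose $f$ divisible by all $a_j$ such that $\theta$ is defined where $f\neq0$. Choose $g$ prime to $f$ such that $D$ is smooth, and enlarge $S$ so that all this holds over $R_0$.

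On the $j$-th line take the lattice $\CO(\lfloor\mathrm{div}(a_j)/2\rfloor)$, and in $H_1$ take $\CO\oplus\CO(-D)$. This defines $\Phi$. Let $A$ be the strict henselization at a point of $D$, and $t$ an equation of $D$. Then $\Phi_A=\Phi_0\perp\langle t\rangle\Phi_1$ with $\Phi_0,\Phi_1$ unimodular and $\Phi_1\neq0$. Both have even rank because the discriminant is trivial, so both are hyperbolic. This gives (1) and (2).

A Lagrangian $W\subset\Phi_1$ gives the unimodular lattice $\Phi_A+t^{-1}W$. Its gerbe of spin structures is trivial over $A$, and so is $\CG_P$. Hence $\theta$ defines a class in $H^1(A[1/t],\mu_2)=\{1,t\}$, which is trivial exactly when $\theta$ extends. Two choices of $W$ in one family differ by an element of $\SO(\Phi_1)(A)$. This lifts to the spin group, so they give the same class. Exchanging one basis vector of $W$ with its dual changes the family. It moves the lattice by $\mathrm{diag}(t,t^{-1})$, which has spinor norm $t$, and so changes the class. Thus $\theta$ extends for exactly one family. The condition can be tested at the generic points of $D$, so these families glue.

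To check (3), pass to the strict henselization of $O$. Then $\Lambda$ lifts to a Lagrangian of $x^*\Phi_1$. An element of the spin group carries this to $x^*W$ for a good $W$, and the claim follows by pullback.
\end{proof}

Enlarging $f$ at the outset, we may store $\theta$ in concrete form. There is a finite Galois \'etale cover $Z\to\CX\setminus D$, with group $P'\twoheadrightarrow P$, over which $\Phi$ has a hyperbolic basis. There is also a $1$-cocycle
\begin{equation}\label{cocycle}
u:P'\times_P\tilde P\to\Spin(H_m)(Z),\qquad u(-1)=-1,
\end{equation}
lifting the descent cocycle of $\Phi$. At a field-valued point, $\theta$ takes a lift $\eta$ to the cocycle $\sigma\mapsto u(\sigma,\eta(\sigma))$.

\subsection{Specialization and transfer}
In the situation of Theorem \ref{lift}, let $P$ be a Sylow $2$-subgroup of $\Gamma$ and $\tilde P$ its preimage. Put $F_1=L^P$ and $R_1=\CO_{F_1}[1/\Sigma]$. The rings of integers can be computed because the ramified primes are known \cite{BL}. A pair $x\in\CO_L^2$ gives the point $(\sigma x_i)_{i,\sigma}$ of our affine space, and $f(x),g(x)\in R_1$.

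\begin{Lemma}\label{point}
In Las Vegas polynomial time one can find $x\in\CO_L^2$ such that $f(x)\neq0$, the elements $f(x),g(x)$ are coprime in $R_1$, and $R_1/(f(x))\cong\Z/n$ for an odd integer $n$.
\end{Lemma}
\begin{proof}
We ignore primes in $\Sigma$ throughout. Choose $x_0$ with $f(x_0)\neq0$, and let $n_0$ be the absolute norm of $f(x_0)$. As $S$ is large, $f$ is nonzero at half of all points, or more, modulo each prime of $R_1$. A few random trials modulo $n_0$, combined by greatest common divisors and the Chinese remainder theorem, give $x_1$ with $f(x_1)$ prime to $n_0$.

For an embedding $\tau:F_1\to\bar\Q$, the polynomial $\tau f$ on $L^2\otimes_\Q\bar\Q$ involves only the coordinates belonging to embeddings of $L$ above $\tau$. So the $\tau f$ are pairwise coprime, and $\tau f$ is prime to $\tau g$. The common zeros of these pairs form a set of codimension two and polynomial degree, which does not contain $x_0$. Vary $x_1$ at random in its class modulo $n_0$ until the line $x(t)=x_0+t(x_1-x_0)$ misses this set. B\'ezout identities in $t$ give an integer $\Delta\neq0$ such that, for all $t\in\Z$, the values of these pairs are coprime outside $\Delta$.

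Take $t\equiv1$ modulo the part of $\Delta$ supported on the primes of $n_0$, and $t\equiv0$ modulo the rest, with $f(x(t))\neq0$. Then $x=x(t)$ has $f(x)$ prime to $\Delta$. So $f(x)$ is prime to $g(x)$, and the numbers $\tau f(x)$ are pairwise coprime. Hence above each rational prime at most one prime divides $f(x)$, and it has local degree one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
(1) Let $\CG$ be the gerbe over $R$ of lifts of the $\Gamma$-torsor $\CO_L[1/\Sigma]$ to $\tilde\Gamma$. Lemma \ref{point} gives $x\in\CX(R_1)$, and $x^*\CG_P$ is the restriction of $\CG$ to $R_1$.

We find a good Lagrangian of $x^*\CR$, which is a projective module over a quotient $\Z/n'$ of $\Z/n$. Compute as though this ring were local, and split $n'$ into coprime factors whenever an element is neither a unit nor nilpotent. In this way we diagonalize the form. For odd $n'$ and units $c,c'$, the congruence $y^2-cz^2\equiv c'\pmod{n'}$ can be solved in Las Vegas polynomial time without factoring $n'$ \cite{AEM}. This is the unconditional form of the method of Pollard and Schnorr. We use it to split off hyperbolic planes until the rank is two. The good family is specified by a square root of the signed discriminant, which we get by evaluating fixed regular functions on $D$. That root gives the last isotropic line.

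By Proposition \ref{generic} we now have a unimodular $R_1$-module $\psi=\Phi_\Lambda$ and an equivalence $\CG_{R_1}\to\CS(\psi)$. The module $q=\Tr_{R_1/R}\psi$ is unimodular. Restriction to $R_1$, this equivalence and the transfer compose to a morphism
\begin{equation}\label{equiv}
\CG\to\CS(q)
\end{equation}
over $R$. On $\mu_2$ it is the $[F_1:F]$-th power. Since this degree is odd, \eqref{equiv} is an equivalence.

If a lift exists, $q$ has trivial discriminant and Clifford invariant, so its signatures are divisible by $8$. If they are not, we stop. Otherwise we make them zero by adding copies of the forms $\pm\langle1,1,1,1,c,c,c,c\rangle$, where $c\in R_0^*$ is positive at exactly one real place. These finitely many forms have trivial Clifford invariant, so they carry spin structures over $R_0$, which we fix. Thus \eqref{equiv} persists for the enlarged $q$.

By Hasse's classification, a lift now exists if and only if $q\otimes F$ is hyperbolic. Proposition \ref{lagrangian} decides this and finds a Lagrangian. As $R$ is principal, we obtain a hyperbolic basis of $q$ over $R$, and so a frame, after exchanging one dual pair if necessary. Under \eqref{equiv} the frame corresponds to an object of $\CG(R)$. This is a lift $\xi$ unramified outside $\Sigma$.

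(2) Compute a completion of $L$ above $\fp$ and its maximal abelian extension of exponent two, which has degree four. All local lifts factor through this field. Choose one, $\eta:G_{F_\fp}\to\tilde\Gamma$, by linear algebra over $\F_2$.

For each prime $\fq\mid\fp$ of $F_1$, the cocycle \eqref{cocycle} turns $\eta$ into a spin structure on $\psi\otimes F_{1,\fq}$. In particular this form is hyperbolic. Find a hyperbolic basis of it in the distinguished family, and lift the change of basis to the spin group. Comparing cocycles gives the quadratic character by which the two spin structures differ. Rescale one vector of the frame so that they agree. This takes a bounded number of operations in an extension of $F_{1,\fq}$ of bounded degree. Treat the added summands likewise.

By (F2) these frames combine to a frame of $q\otimes F_\fp$ that represents the image of $\eta$ under \eqref{equiv}. Comparing it with the global frame by (F1) gives $a\in F_\fp^*/F_\fp^{*2}$. The restriction of $\xi$ is the twist of $\eta$ by the character of $F_\fp(\sqrt a)$.

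All the local fields have polynomial degree, and all the bases can be taken with entries and determinants of polynomially bounded valuation. In (F1), choose the complement modulo $\fp$ in the $\CO_{F,\fp}$-lattice spanned by the global hyperbolic basis, and lift it. Only the valuation and the leading digit of the determinant are needed, so polynomial precision suffices.
\end{proof}

\section{The algorithm}\label{algorithm}
Fix a compatible system of exponent $e$. Enlarge $F'$ so that it is Galois over $F$ and Proposition \ref{etale} applies to $X$ over $F'$. Let $H$ be the realization induced from $H^*(X)(w)$ to $G_F$, and let $h=\dim H$. After enlarging $S$, it is unramified outside $S\cup\{\ell\}$, and its Frobenius polynomials lie in $\Q[T]$ and do not depend on $\ell$.

Let $\mathcal L$ be the set of primes $\ell$ that split completely in $F'$ and $E$ and satisfy $\ell^2\not\equiv1\pmod{2^a}$. Fix $a$ so large that $\mathcal L$ has positive density. For $\ell\in\mathcal L$ the Sylow $2$-subgroups of $\GL_h(\F_\ell)$ have order at most some fixed $b$. Enlarge $S$ as Section \ref{lifting} requires.

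\subsection{Recognizing the representation}
Let $\ell\in\mathcal L$, and let $\vartheta$ be a fundamental character of tame inertia of level $m=(n+h)!$. A \emph{candidate} is a semisimple $\sigma:G_F\to\GL_n(\F_\ell)$ with the following properties, where $C$ is a fixed large constant.
\begin{enumerate}
\item[(i)] It is unramified outside $S\cup\{\ell\}$.
\item[(ii)] On each inertia group above $\ell$, its constituents over $\bar\F_\ell$ are of the form $\vartheta^{a_0+a_1\ell+\dots+a_{m-1}\ell^{m-1}}$ with $|a_j|\leq C$.
\item[(iii)] For $\gamma\in G_{F'}$, the $e$-th power of each eigenvalue of $\sigma(\gamma)$ is an eigenvalue of $\gamma$ on $H_\ell$.
\end{enumerate}
For large $\ell$ and $\lambda\mid\ell$, the semisimplified reduction $\bar\rho_\lambda$ is a candidate. It is defined over $\F_\ell$ because its characteristic polynomials are. Property (ii) follows from Definition \ref{system}(b) by \cite{FL}, and holds for $H_\ell$ for the same reason. Property (iii) follows from Definition \ref{system}(c) by Chebotarev's theorem.

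The use of tame inertia in the next proof goes back to Serre \cite{Serre72}.

\begin{Lemma}\label{test}
There is a constant $c$ with the following property. If $\ell>c$, and a candidate $\sigma$ has Frobenius polynomial $P_\fq\bmod\lambda$ at all $\fq$ outside $S$ of norm at most $c$, then $\sigma\cong\bar\rho_\lambda$.
\end{Lemma}
\begin{proof}
Otherwise there is a counterexample $(\ell_i,\lambda_i,\sigma_i)$ for every $c=i$. Fix a nonprincipal ultrafilter; ``almost all $i$'' refers to it. The ultraproduct $\Omega$ of the fields $\bar\F_{\ell_i}$ is algebraically closed of characteristic zero. Let $\Gamma^*\subset\GL_{2n+h}(\Omega)$ be the ultraproduct of the images of $\sigma_i\oplus\bar\rho_{\lambda_i}\oplus H_{\ell_i}$, and let $\mathbf M$ be its Zariski closure. By \L o\'s's theorem, the equations of $\mathbf M^\circ$ define Galois extensions $F_i''/F$ with group $\pi_0(\mathbf M)$ for almost all $i$.

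We claim that almost all $F_i''$ are unramified above $\ell_i$. The image of an inertia group is generated by an $\ell_i$-group, which dies in $\pi_0(\mathbf M)$, and a cyclic group of order prime to $\ell_i$. By (ii), the cyclic group is conjugate to a group of diagonal matrices whose entries are monomials in $y,y^{\ell_i},\dots,y^{\ell_i^{m-1}}$, with $y\in\F_{\ell_i^m}^*$. The exponents are the same for almost all $i$. No nonzero polynomial of degree less than $\ell_i-1$ vanishes on all these tuples. So the ultraproduct of the cyclic groups is dense in a torus, and lies in $\mathbf M^\circ$. This proves the claim. By Hermite's theorem, almost all $F''_i$ equal one field $F''$.

Let $\mathbf C$ be a component of $\mathbf M$, corresponding to $\bar\gamma\in\Gal(F''/F)$. Each prime $\fq$ outside $S$ whose Frobenius class contains $\bar\gamma$ gives a point $\phi_\fq\in\mathbf C$. Let $\chi:\mathbf C\to\A^h$ be the characteristic polynomial on $H$. The points $\chi(\phi_\fq)$ are rational, so their vanishing ideal is generated by rational polynomials. By Chebotarev's theorem, such a polynomial vanishes modulo $\ell_i$ at the characteristic polynomial of every element of $G_F$ above $\bar\gamma$. It therefore vanishes on $\chi(\mathbf C)$. So the points $\chi(\phi_\fq)$ are dense in $\chi(\mathbf C)$.

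Let $d$ be the regular function on $\mathbf C$ given by the difference of corresponding coefficients of the characteristic polynomials of the first two blocks. It vanishes at every $\phi_\fq$. Put $r=[F':F]$. By (iii), the eigenvalues of both blocks at $\gamma$ are roots of the monic polynomial $\det(T^{er}-\gamma^r|H)$. Hence $d$ is integral over $\Omega[\chi]$. Take a monic equation of least degree for $d$. Its constant term vanishes at every $\chi(\phi_\fq)$, so it is zero on $\mathbf C$. As $\mathbf C$ is irreducible, minimality forces $d=0$.

Thus $\sigma_i$ and $\bar\rho_{\lambda_i}$ have the same characteristic polynomials for almost all $i$. By Brauer--Nesbitt they are isomorphic, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{compatible}}
By Definition \ref{system}(c) and the Weil conjectures, there is a constant $C'$ such that $\Nm\fp^{C'}P_\fp$ has coefficients in $\CO_E$, with conjugates of absolute value at most $\Nm\fp^{O(1)}$. By the Chinese remainder theorem it suffices to compute $P_\fp\bmod\lambda$ for all $\lambda\mid\ell$. Here $\ell$ runs through the primes of $\mathcal L$ between a fixed bound and $O(\log\Nm\fp)$, omitting the prime below $\fp$.

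For such an $\ell$, Proposition \ref{etale} computes the field $L/F$ cut out by $H_\ell$, and the action of $\Gamma=\Gal(L/F)\subset\GL_h(\F_\ell)$. The group $G_L$ is contained in $G_{F'}$. By Definition \ref{system}(c) it acts unipotently on $\bar\rho_\lambda^{\otimes e}$. So $\bar\rho_\lambda(G_L)$ is the product of an $\ell$-group and a group of scalars of order dividing $e$. The $\ell$-group is normal in the image of a semisimple representation, hence trivial.

Suppose $e=1$. Then $\bar\rho_\lambda$ factors through $\Gamma$. Compute the irreducible $\F_\ell[\Gamma]$-modules, which takes deterministic time polynomial in $\ell$ \cite{Ronyai}. List the $\ell^{O(1)}$ semisimple modules of dimension $n$. Inertia groups above $\ell$ are computed in $\CO_L$. A Frobenius element at an unramified prime $\fq$ is found by testing, for each $\gamma\in\Gamma$, whether the elements $\gamma^{-1}y-y^{\Nm\fq}$ generate a proper ideal of $\CO_L/\fq\CO_L$. So we can check (i)--(iii) and the condition of Lemma \ref{test}. This identifies $\bar\rho_\lambda$, and we evaluate it at $\fp$. No random bits are used.

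Suppose $e=2$. Then $\bar\rho_\lambda$ induces a homomorphism $\Gamma\to\GL_n(\F_\ell)/\{\pm1\}$. Pulling back $\GL_n(\F_\ell)$ gives a central extension $\tilde\Gamma$, and $\bar\rho_\lambda$ factors through a lift $G_F\to\tilde\Gamma$ unramified outside $\Sigma=S\cup\{\ell\}$. The group $H^2(\Gamma,\{\pm1\})$ embeds into the cohomology of a Sylow $2$-subgroup, so it has bounded order. Apply Theorem \ref{lift} to each of its classes.

Two lifts unramified outside $\Sigma$ differ by the character $\chi_u$ of $F(\sqrt u)$, with $u$ in the bounded group $R^*/R^{*2}$. Hence $\bar\rho_\lambda$ is one of the $\ell^{O(1)}$ representations
\[
(\sigma\circ\xi)\otimes\chi_u,
\]
where $\xi$ is one of the computed lifts and $\sigma$ is a semisimple $n$-dimensional representation of the corresponding $\tilde\Gamma$ with $\sigma(-1)=-1$. All of them are semisimple and satisfy (i). Property (iii) involves only squares of eigenvalues and is checked on $\Gamma$. Theorem \ref{lift}(2) computes their restrictions to the decomposition groups above $\ell$ and at the test primes. So we can check (ii), and Lemma \ref{test} identifies $\bar\rho_\lambda$. One more application of Theorem \ref{lift}(2), at $\fp$, gives $P_\fp\bmod\lambda$.

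In both cases each $\ell$ takes time polynomial in $\ell$ and $\log\Nm\fp$. This proves Theorem \ref{compatible}, and with it Theorems \ref{gln} and \ref{main}. \qed

\end{document}
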